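# Being homeomorphic to a real algebraic set is not a local property, and is NP-hard to decide

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at most three, explicit local conditions characterize the compact polyhedra that are homeomorphic to real algebraic sets. We show that no local characterization exists in dimension four or more. We construct a compact 4-dimensional polyhedron that is locally homeomorphic to real algebraic sets but is not homeomorphic to any real algebraic or real analytic set. In particular, the McCrory–Parusiński conditions are not sufficient. We also show that no system of characteristic numbers can recognize the links of points in 4-dimensional real algebraic sets. Finally, it is NP-hard to decide whether a 4-dimensional simplicial complex is homeomorphic to a real algebraic set.

## 1. Introduction

Which compact polyhedra are homeomorphic to real algebraic sets? Call such a polyhedron *realizable*. Call a space an *algebraic link* if it is homeomorphic to the link of a point in a real algebraic set.

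### Previous results

Closed smooth manifolds are realizable by the theorem of Nash and Tognoli. Closed PL manifolds are realizable by work of Akbulut, King and Taylor; see the survey [A]. For general polyhedra the following is known.

* Sullivan [S] proved that algebraic links have even Euler characteristic. In dimension at most 2 this condition characterizes realizability (Benedetti–Dedò [BD], and Akbulut–King; see [AK]).
* Akbulut and King [AK] proved that a compact polyhedron of dimension at most 3 is realizable if and only if five characteristic numbers in $\mathbb Z/2$ vanish on every link.
* McCrory and Parusiński [MP1] recovered these numbers from algebraically constructible functions. Parusiński and Szafraniec [PS] identified these functions with the sums of signs of polynomials; see also Coste–Kurdyka [CK].
* Using that theorem, McCrory and Parusiński [MP2] found $2^{43}-43$ independent characteristic numbers that vanish on the links of a 4-dimensional real algebraic set.

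Whether these last conditions suffice was left open, both for a polyhedron to be realizable [M] and for a 3-dimensional algebraic set to be an algebraic link [MP3, §4]. The programme of characterizing real algebraic sets by characteristic numbers of links is described in [A, §3]. That survey and [M] also report Previte's progress on necessary conditions and on sufficient conditions in dimension four. All the obstructions above are local.

### New results

**Theorem A.** *There is a compact 4-dimensional polyhedron that is the union of three open subsets, each homeomorphic to a real algebraic set, but is not homeomorphic to any real algebraic set or real analytic set.*

This polyhedron satisfies every local topological condition that real algebraic sets satisfy. So the McCrory–Parusiński conditions are not sufficient, and no further local conditions can make them sufficient.

**Theorem B.** *There are compact 3-dimensional real algebraic sets $F_*,F_a,F_0$ such that $F_*\sqcup F_a$ and $F_a\sqcup F_0$ are algebraic links, but $F_*\sqcup F_0$ is not.*

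*Every topological invariant of compact real algebraic sets of dimension at most 3 that takes values in an abelian group, is additive under disjoint union, and vanishes on algebraic links also vanishes on $F_*\sqcup F_0$.*

Thus characteristic numbers cannot solve even the local problem.

**Theorem C.** *For each fixed $n\ge4$, it is NP-hard to decide whether a finite $n$-dimensional simplicial complex is realizable. This remains true for complexes that have a realizable two-sheeted covering space, and some such complexes are not realizable.*

Dimension four is optimal. By the Akbulut–King theorem, realizability in dimension at most 3 is local and is detected by characteristic numbers. The formulas in [MP3, §4] compute these numbers in polynomial time.

### Idea of the proof

Along a curve in a real algebraic surface, normalization groups the adjacent sheets into pairs. Suppose the sheets are labelled by the signs of three polynomials. The sign changes across the pairs then give an invariant that is constant along irreducible algebraic curves. The labelled topological surface restricts this invariant to a list of values, but need not determine it. An algebraic structure must therefore choose values consistently, and this is a colouring problem.

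We encode the labels in the topology by attaching 2-dimensional fibres to the surface. The Parusiński–Szafraniec theorem then forces the labels to be signs of polynomials in every algebraic structure on the resulting space.

Sign changes across curves are the geometric form of Bröcker's fans, which Bonnard applied to algebraically constructible functions (see [MP3, §3]). Our use of an umbrella to mark a stratum is modelled on Akbulut and King's example, as explained in [M]. The pinching in Section 4 is an explicit case of their algebraic blowing down [AK].

## 2. Tools

We use standard semialgebraic geometry [BCR]. Homeomorphisms are not assumed to be semialgebraic unless we say so.

A function on a locally compact semialgebraic set $X$ is *constructible* if it takes finitely many rational values and has semialgebraic level sets. The link operator $\Lambda$ is the linear operator on these functions given by
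$$\Lambda\mathbf 1_A(x)=\chi(\text{link of $x$ in $A$})$$
for closed semialgebraic $A$. Put $\tilde\Lambda=\frac12\Lambda$. A function on a real algebraic set is *algebraically constructible* if it is a finite sum of signs of polynomials.

We use the following published results.

**(F1)** [PS, Theorems 6.1 and 6.4], [MP1, Theorem 2.5]. The algebraically constructible functions on a real algebraic set form a ring that is preserved by $\tilde\Lambda$. In particular, a real algebraic curve has an even number of half-branches at each point.

**(F2)** [PS, Corollary 6.3], [CK]. Let $\psi$ be algebraically constructible on an irreducible real algebraic set. There are an integer $\mu$ and a polynomial $q$ such that, outside a proper algebraic subset, $q\neq0$ and $\psi\equiv\mu+\operatorname{sgn}q\pmod 4$.

**(F3)** [MP1, A.7]. If two constructible functions correspond under a homeomorphism of open sets, so do their images under $\Lambda$.

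To see that this holds locally as stated, write the indicator of a level set $A$ as $\mathbf 1_{\bar A}-\mathbf 1_{\bar A\setminus A}$ and iterate. This reduces the claim to closed $A$, where $\Lambda\mathbf 1_A(x)=\mathbf 1_A(x)-\chi(A,A\setminus\{x\})$ is computed from local homology.

**(F4)** [BKPR, Theorem 1.2]. Every germ of a real analytic set in $\mathbb R^n$ is carried to the germ of a real algebraic set by a local homeomorphism $\phi$ of $\mathbb R^n$ such that $\phi$ and $\phi^{-1}$ send analytic arcs to analytic arcs.

We need (F4) only for the assertions about analytic sets.

On any $X$ define
$$\alpha=\tilde\Lambda\mathbf 1_X,\qquad m_j=\tilde\Lambda(\alpha^j)\quad(j=1,2,3).$$
By (F3) these functions are local topological invariants. By (F1) they are algebraically constructible when $X$ is algebraic.

**Lemma 1.** *Suppose the germ $(X,x)$ is homeomorphic to $(\mathbb R^2\times S,(0,v))$, where $v$ is a vertex of a simplicial complex $S$ of dimension at most 2. Let $n_\sigma$ be the number of triangles containing the edge $\sigma$. Then*
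$$m_j(x)=\frac12\sum_{\sigma\ni v}\Bigl(1-\frac{n_\sigma}2\Bigr)^j. \tag{1}$$
*If every $n_\sigma$ lies in $\{0,2,4,6\}$, then $m_2(x)-m_1(x)$ is congruent modulo 2 to the number of edges at $v$ with $n_\sigma\in\{4,6\}$.*

*Proof.* Multiplying a space by $\mathbb R$ suspends its links, and so replaces $\Lambda\varphi$ by $2\varphi-\Lambda\varphi$. Doing this twice changes nothing, so we may compute on $S$. There $\alpha=0$ on open triangles, and $\alpha=1-n_\sigma/2$ on the open edge $\sigma$. This gives (1). An edge with $n_\sigma=0,2,4,6$ contributes $0,0,1,3$, respectively, to $m_2-m_1$. ∎

We call $n_\sigma$ the number of *sheets* along $\sigma$. An edge is *heavy* if it has 4 or 6 sheets.

## 3. The construction

### Colours and labels

Let $\Gamma=\mathbb F_2^2=\{0,a,b,c\}$ be the set of *colours*. Let $V=\mathbb F_2\times\Gamma=\mathbb F_2^3$ be the set of *labels*. A vector $t\in(\mathbb R\setminus\{0\})^3$ has the label $\ell$ defined by $\ell_i=1$ if $t_i>0$ and $\ell_i=0$ if $t_i<0$. In numerical formulas we regard the coordinates of a label as the integers 0 and 1.

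We use five *types*: one for each $\gamma\in\Gamma$, and one denoted $*$. Each type $T$ has four labels and a list $L(T)$ of colours.

| Type $T$ | Four labels | List $L(T)$ |
|---|---|---|
| $\gamma\in\Gamma$ | $(1,0),\ (0,0),\ (0,\gamma),\ (0,\gamma)$ | $\{0,\gamma\}$ |
| $*$ | $(1,0),\ (0,a),\ (0,b),\ (0,c)$ | $\{a,b,c\}$ |

The four labels always have sum $(1,0)$. This has two consequences.

* For $i=2,3$, an even number of the four labels have $\ell_i=1$.
* If the four labels are split into two pairs, the sums of the pairs are $(0,\delta)$ and $(1,\delta)$ for some $\delta\in\Gamma$.

We call $\delta$ the *colour of the pairing*. The list $L(T)$ is exactly the set of colours of the pairings.

### The fibres

For $t\in\mathbb R^3$ we define a compact algebraic set $K_t\subset\mathbb R^5$, with coordinates $(\rho,\tau,x,y,w)$. It is the union of five pieces. Each piece satisfies
$$\rho^2+\tau^2=\rho,$$
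so it lies over a circle on which $0\le\rho\le1$. The remaining equations are
$$
\begin{aligned}
P_0:&\quad w=0, && (x^2+y^2)^2=\tau y^2,\\
P_1:&\quad w=\rho,\ \ y=0, && x^2=t_1\rho,\\
P_2:&\quad w=2\rho, && (x^2+y^2)^2=t_2\rho y^2,\\
P_3:&\quad w=3\rho, && (x^2+y^2)^2=t_3\rho y^2,\\
P_4:&\quad y=0, && x^2+(w-4\rho)^2=\rho^2 .
\end{aligned}
$$
The plane curve $(x^2+y^2)^2=ry^2$ is a figure eight, made of two tangent circles, when $r>0$. It is a single point when $r\le0$. Thus $\dim K_t=2$.

Over $\rho=0$ every piece is just the origin, which we call $p$. Over $\rho>0$ the pieces are disjoint, except that $P_3$ and $P_4$ meet along $x=y=0$, $w=3\rho$. The umbrella $P_0$ has exactly two points with $\tau=0$, namely $p$ and $p'=(1,0,0,0,0)$.

For a continuous semialgebraic map $g:A\to\mathbb R^3$, put
$$K(A,g)=\{(\xi,k):\xi\in A,\ k\in K_{g(\xi)}\}.$$

**Lemma 2.** *If $\operatorname{sgn}g_i=\operatorname{sgn}g_i'$ for $i=1,2,3$, then $K(A,g)$ and $K(A,g')$ are semialgebraically homeomorphic over $A$.*

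*Proof.* On $P_i$, for $i=1,2,3$, multiply $(x,y)$ by $\sqrt{g_i'/g_i}$ wherever $g_i>0$. Use the identity everywhere else. These prescriptions agree where pieces meet. On $P_i\subset K_t$ we have $x^2+y^2\le|t_i|$. So the map and its inverse are continuous also where $g_i=g'_i=0$. ∎

### Five 3-dimensional algebraic sets

Let $H\subset\mathbb R^4$ be the union of the three circles
$$
\begin{gathered}
\{\xi_0^2+\xi_1^2=1,\ \xi_2=\xi_3=0\},\qquad
\{\xi_0^2+\xi_2^2=1,\ \xi_1=\xi_3=0\},\\
\{(\xi_0-2)^2+\xi_3^2=1,\ \xi_1=\xi_2=0\}.
\end{gathered}
$$
It is a graph with two vertices, $o=(-1,0,0,0)$ and $o'=(1,0,0,0)$. Four arcs join $o$ to $o'$, and there is a loop at $o'$. So $o$ has degree 4 and $o'$ has degree 6.

Suppose the arcs $\xi_1>0$, $\xi_1<0$, $\xi_2>0$, $\xi_2<0$ are given labels $\ell,\ \ell+u,\ \ell',\ \ell'+u'$. Choose vectors $\varepsilon,\varepsilon'\in\mathbb R^3$ with labels $\ell,\ell'$, and set
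$$g_i(\xi)=\varepsilon_i\,\xi_1^{\,2-u_i}+\varepsilon_i'\,\xi_2^{\,2-u_i'}+|\xi|^2-1\qquad(i=1,2,3).\tag{2}$$
Then $g$ vanishes at $o$ and $o'$, has the prescribed label on each open arc, and has label $(1,1,1)$ on the open loop.

For a type $T$, put its four labels on the four arcs and define
$$F_T=K(H,g).$$
This is a compact real algebraic set of dimension 3. Every permutation of the four arcs is induced by a semialgebraic homeomorphism of $H$. So by Lemma 2, $F_T$ depends only on $T$ up to semialgebraic homeomorphism.

### The polyhedra

A *typed graph* is a finite graph $G$ with a type assigned to each edge. We allow multiple edges, but no loops or isolated vertices. Write $F_e$ and $L(e)$ for the algebraic set and the list belonging to the type of $e$.

Form $X(G)$ by replacing each edge $e$ by $[0,1]\times F_e$, with the two ends collapsed to the two endpoints of $e$. Thus each edge is replaced by the suspension of $F_e$. The result is a compact 4-dimensional polyhedron. The link of a vertex $v$ of $G$ in it is $\bigsqcup_{e\ni v}F_e$.

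A *colouring* of $G$ assigns to each edge $e$ a colour in $L(e)$. It is *even* if, at every vertex, each colour occurs on an even number of the incident edges.

**Theorem D.** *For a typed graph $G$ the following are equivalent.*

1. *$G$ has an even colouring.*
2. *$X(G)$ is semialgebraically homeomorphic to a real algebraic set.*
3. *$X(G)$ is homeomorphic to a real algebraic set.*
4. *$X(G)$ is homeomorphic to a real analytic set.*

The implications 2 ⇒ 3 ⇒ 4 are trivial. Section 4 proves 1 ⇒ 2. Sections 5 and 6 prove 3 ⇒ 1 and 4 ⇒ 1.

## 4. From an even colouring to an algebraic set

Fix an even colouring. Each colour class has even degree at every vertex, so the edges of $G$ split into monochromatic cycles.

Represent the $j$-th cycle by the circle $|z|^2=j$ in $\mathbb R^2$, with marked points for its vertices. Let $B$ be the union of these circles, and let $B_0$ be the set of marked points. The open arcs of $B\setminus B_0$ correspond bijectively to the edges of $G$.

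**Step 1: a polynomial family over $B$.** Consider a cycle of colour $\gamma$, and put $u=(0,\gamma)$ and $u'=(1,\gamma)$. For each of its edges $e$ we have $\gamma\in L(e)$. So the four labels of $e$ can be written as
$$\ell_e,\quad \ell_e+u,\quad \ell'_e,\quad \ell'_e+u'.$$

Any assignment of signs to the open arcs of a circle is realized by a polynomial. For each negative arc, take an affine function that vanishes on its chord and is negative on that arc, and multiply these functions together. Hence there are polynomial maps $\varepsilon(z)$ and $\varepsilon'(z)$ that have labels $\ell_e$ and $\ell_e'$ on each arc $e$ of the circle.

Substitute $\varepsilon(z)$ and $\varepsilon'(z)$ in (2). The exponents are the same on all arcs of the circle, because the cycle is monochromatic. So the result is a polynomial in $(z,\xi)$.

Combine the different circles by Lagrange interpolation in $|z|^2$. We obtain a polynomial map $g:B\times H\to\mathbb R^3$. For $z$ in the open arc $e$, the map $g(z,\cdot)$ has signs independent of $z$, and these are the signs that define $F_e$.

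**Step 2: pinching.** Number the vertices of $G$ as $1,\dots,r$. Choose a polynomial $f_1$ that takes the value $v$ at each marked point representing the vertex $v$. Put
$$f_2(z)=\prod_{z_0\in B_0}|z-z_0|^2,\qquad f=(f_1,f_2),\qquad \eta(\omega)=\omega_2^2+\prod_{v=1}^r(\omega_1-v)^2 .$$
The function $\lambda=\eta\circ f$ is nonnegative and vanishes exactly on $B_0$.

Choose an integer $d>\max(\deg f,\deg g)$. On the compact set $A=K(B\times H,\lambda^dg)$ define
$$\Phi(z,\xi,k)=\bigl(f(z),\ \lambda(z)z,\ \lambda(z)\xi,\ \lambda(z)k\bigr),$$
and let $Y=\Phi(A)$.

The map $\Phi$ is injective where $\lambda\ne0$. It sends everything over the marked points representing $v$ to the single point $((v,0),0,0,0)$, and sends nothing else there. By Lemma 2, the part of $A$ over the open arc $e$ is a product $(0,1)\times F_e$. As $z$ approaches a marked point, the image of the fibre over $z$ shrinks uniformly to the point assigned to that vertex.

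We therefore have a continuous semialgebraic bijection $X(G)\to Y$. It is a homeomorphism by compactness.

**Step 3: $Y$ is algebraic.** Suppose a nonempty algebraic set $P$ is defined by equations whose top-degree forms have no common real zero except the origin. Homogenize the equations with a new variable $\lambda$. For each fixed real $\lambda$, including $\lambda=0$, the solution set is $\lambda P$.

This applies to every circle of $B$ and of $H$. It also applies to every piece $P_i$ of $K_t$, whose top-degree forms do not involve $t$. Taking unions, we see that the conditions
$$z'\in\lambda B,\qquad \xi'\in\lambda H,\qquad k'\in\lambda K_t \tag{3}$$
are algebraic in $(\lambda,t,z',\xi',k')$.

Now consider the points $(\omega,z',\xi',k')$ that satisfy (3) with
$$\lambda=\eta(\omega),\qquad t=\lambda^dg(z'/\lambda,\xi'/\lambda),$$
and also satisfy
$$\lambda^d\bigl(\omega-f(z'/\lambda)\bigr)=0 .$$
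By the choice of $d$, both expressions containing quotients are polynomials divisible by $\lambda$. So these points form an algebraic set.

Where $\lambda\neq0$, the conditions say exactly that the point is the image under $\Phi$ of $(z',\xi',k')/\lambda\in A$. Where $\lambda=0$, they say that it is one of the points $((v,0),0,0,0)$. Hence this algebraic set is $Y$. This proves 1 ⇒ 2. ∎

## 5. The topology determines the labels

Write $X=X(G)$. Each $F_e$ contains $H\times\{p\}$. Let $Z\subset X$ be the union of the suspensions of these graphs. It is a polyhedron of pure dimension 2.

Identify $G$ with the subset of $Z$ swept out by the points $(o,p)$. Let $G'$ be the copy of $G$ swept out by the points $(o',p)$. Then $Z$ has four sheets along each open edge of $G$, and six along each open edge of $G'$. The set of points at which $Z$ is a topological surface is
$$Z^\circ=Z\setminus(G\cup G').$$
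The labels on $H\setminus\{o,o'\}$ give a locally constant function $\ell:Z^\circ\to V$. The four sheets along an edge $e$ of $G$ carry the four labels of its type.

Let
$$R=\{x\in X:\ m_1(x)\text{ is an odd integer and }m_2(x)\text{ is an even integer}\}.$$

**Lemma 3.** *We have $Z^\circ\subset R$ and $\dim(R\setminus Z^\circ)\le1$. On $Z^\circ$, the functions*
$$\psi_1=m_2-2,\qquad \psi_2=m_2+m_3+1,\qquad \psi_3=m_1-m_3$$
*satisfy $\psi_i\equiv2\ell_i\pmod4$.*

*Proof.* Consider a point of $(0,1)\times F_e$ whose second coordinate is $(\xi,k)$.

**Case 1: $\xi\notin\{o,o'\}$.** By Lemma 2, $X$ is locally $\mathbb R^2\times K_t$, where $t=g(\xi)$. Let $\ell$ be the label of $t$.

Suppose first that $k=p$, so that the point lies in $Z^\circ$. The edges of $K_t$ at $p$ that can contribute to (1) are as follows.

| Piece | Edges at $p$ | Contribution to $m_j$ |
|---|---|---|
| $P_0$ | one with 4 sheets, one with none | $\frac12((-1)^j+1)$ |
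| $P_1$ | $4\ell_1$ edges with no sheets | $2\ell_1$ |
| $P_2$ | two, each with $4\ell_2$ sheets | $(1-2\ell_2)^j$ |
| $P_3\cup P_4$ | two, each with $2+4\ell_3$ sheets | $(-2\ell_3)^j$ |

Adding the contributions gives
$$
\begin{aligned}
m_1&=1+2\ell_1-2\ell_2-2\ell_3,\\
m_2&=2+2\ell_1+4\ell_3,\\
m_3&=1+2\ell_1-2\ell_2-8\ell_3 .
\end{aligned}
$$
This proves $Z^\circ\subset R$ and the three congruences.

If $k=p'$, only $P_0$ contributes, and $m_1=0$. At every other point, $K_t$ is locally the product of an interval and a graph with even degrees. There $\alpha$ is an integer and $m_j=\alpha^j$, so $m_1\equiv m_2\pmod2$. None of these points lies in $R$.

**Case 2: $\xi\in\{o,o'\}$ and $k\notin\{p,p'\}$.** Here $\rho>0$, and $\tau\ne0$ if $k\in P_0$. Rescaling the pieces shows that $F_e$ is locally the product of an arc of the $(\rho,\tau)$-circle and the slice $S$ obtained by fixing $(\rho,\tau)$. Thus $X$ is locally $\mathbb R^2\times S$.

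For $i=2,3$, let $h_i$ be the number of half-edges of $H$ at $\xi$ on which $g_i>0$. This number is even: the four arcs contribute an even number, and the loop at $o'$ contributes two. We count the heavy edges of $S$ at our point.

* If $k\in P_0$, then $S$ is locally the product of $H$ with a point or a figure eight. In the first case there are no heavy edges. In the second, let $n\in\{4,6\}$ and $n'\in\{2,4\}$ be the degrees in the two factors. There are $n$ edges with $n'$ sheets and $n'$ edges with $n$ sheets.
* If $k\in P_1$, then $S$ has local dimension at most 1, so there are no heavy edges.
* If $k\in P_2$, there is one edge over each half-edge of $H$. It has four sheets if $g_2>0$ there, and none otherwise. So there are $h_2$ heavy edges.
* If $k\in P_3\cup P_4$, then $k\in P_4$, because $g_3(\xi)=0$. The piece $P_4$ gives $H\times S^1$, which has two heavy edges along $\{\xi\}\times S^1$. If also $k\in P_3$, there are $h_3$ further heavy edges, each with six sheets.

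In each case all sheet numbers lie in $\{0,2,4,6\}$, and the number of heavy edges is even. By Lemma 1, $m_2-m_1$ is even, so the point is not in $R$.

The remaining points of $X$ are the vertices of $G$ and the points with $\xi\in\{o,o'\}$ and $k\in\{p,p'\}$. They form a set of dimension 1. ∎

## 6. From an algebraic structure to an even colouring

**Proposition 4.** *Let $U\subset X(G)$ be open. Suppose $U$ is identified, by a homeomorphism, with an open semialgebraic subset of a real algebraic set $Y$. Then the non-vertex points of $G\cap U$ can be coloured in a locally constant way so that the following hold.*

*(a) The colours on an edge $e$ belong to $L(e)$.*

*(b) At each vertex in $U$, each colour occurs on an even number of half-edges.*

*(c) Call two distinct sheets of $Z$ at $x\in G\cap U$ joined if an analytic arc in $Y$ passes from one to the other through $x$. For all but finitely many $x$, this relation is a pairing of the four sheets, and the colour of this pairing is the colour of $x$.*

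*Proof.* In this proof $Z,Z^\circ,G,G',R$ denote the intersections of these sets with $U$. The words "semialgebraic" and "algebraic" refer to $Y$. We may assume $G\neq\emptyset$.

**Step 1: these sets are semialgebraic.** By (F3), the functions $m_j$ of $Y$ agree on $U$ with those of $X(G)$. So $R$ is semialgebraic.

By Lemma 3, $Z$ is the closure in $U$ of the set where $R$ has local dimension 2. The set $Z^\circ$ is where $Z$ is a topological surface. Local topological type is constant along the open simplices of a semialgebraic triangulation, so $Z$ and $Z^\circ$ are semialgebraic.

After the finitely many vertices are removed, $G$ and $G'$ are unions of connected components of what remains of $Z\setminus Z^\circ$. So they are semialgebraic too.

**Step 2: the labels are signs of polynomials.** Let $W$ be the Zariski closure of $Z^\circ$. It contains $Z$. Each irreducible component $W_k$ has dimension 2, and $Z^\circ\cap W_k$ is Zariski dense in it.

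The algebraically constructible function $m_1(m_2+1)$ is odd on $Z^\circ$. By (F2) it is therefore odd on each $W_k$ outside a proper algebraic subset. On $U$ it is odd exactly on $R$. Lemma 3 now gives
$$\dim\bigl((W\cap U)\setminus Z^\circ\bigr)\le1 .$$
Apply (F2) also to $\psi_i$ on $W_k$, and call the resulting polynomial $q_{k,i}$.

Let $N_k$ be the normalization of $W_k$, that is, the spectrum of the integral closure of its ring of polynomial functions. Let $N=\bigsqcup N_k$, and let $\nu:N(\mathbb R)\to W$ be the induced map. Normalization is a finite morphism, so $\nu$ is proper with finite fibres. The normal surface $N$ has only finitely many singular points.

We can now choose an algebraic subset $E\subset W$ of dimension at most 1 with the following properties.

* Over $W\setminus E$ the normalization is an isomorphism.
* $(W\cap U)\setminus E=Z^\circ\setminus E$.
* The polynomial $q_{k,i}$ does not vanish on $W_k\setminus E$. At two points of $(W_k\cap U)\setminus E$, its signs agree if and only if the values of $\ell_i$ agree.

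The last property follows from $2\ell_i\equiv\psi_i\equiv\mu_{k,i}+\operatorname{sgn}q_{k,i}\pmod 4$. The second property implies $G\subset E$.

**Step 3: an invariant of curves.** Let $C$ be an irreducible component of the Zariski closure of $G$. Since $G$ has no isolated points, $C$ is a curve containing infinitely many points of $G$. It is a component of $E$.

For each prime divisor $D\subset N_k$ lying over $C$, put
$$u(D)=(\operatorname{ord}_Dq_{k,1},\ \operatorname{ord}_Dq_{k,2},\ \operatorname{ord}_Dq_{k,3})\bmod 2\ \in V .$$
Let $\mathbb F_2[V]$ be the $\mathbb F_2$-vector space with basis $\{[u]:u\in V\}$. Define
$$\kappa(C)=\sum_D\deg(D/C)\,[u(D)]\ \in\mathbb F_2[V],$$
where $D$ runs over all prime divisors of $N$ lying over $C$.

All but finitely many points $x\in C\cap U$ have the following properties. We call such points *general*.

* The point $x$ is not a vertex of $G$. It is a nonsingular point of $C$, and $E=C$ near $x$.
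* Near $x$, the curve $C$ lies in just one of the sets $G$, $G'$, $Z^\circ$, $U\setminus Z$. It is an open edge of a fixed triangulation compatible with these sets.
* Each map $D\to C$ is étale over $x$.
* Each point of $N$ over $x$ is nonsingular and lies on exactly one $D$. If $\zeta$ is a local equation of that $D\subset N_k$, then $q_{k,i}$ is a unit times $\zeta^{\operatorname{ord}_Dq_{k,i}}$ at that point.

Fix a general $x$. The sheets of $Z$ along $C$ at $x$ are the connected components of the germ of $Z\setminus C$ at $x$. This germ equals the germ of $W\setminus E$. Since $\nu$ is proper and is a homeomorphism over $W\setminus E$, the sheets correspond bijectively to the local components of $N(\mathbb R)\setminus\nu^{-1}(C)$ at the points of $\nu^{-1}(x)$.

Near such a point, $N(\mathbb R)$ is a disc that $D$ cuts into two halves. Thus **the real points over $x$ split the sheets into pairs**. The sign of $q_{k,i}$ differs on the two halves exactly when $\operatorname{ord}_Dq_{k,i}$ is odd. So the two labels of the pair have sum $u(D)$.

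There are $\deg(D/C)$ complex points of $D$ over $x$, and the non-real ones occur in conjugate pairs. So the number of real ones is congruent to $\deg(D/C)$ modulo 2. Consequently, at every general point $x\in C\cap U$,
$$\kappa(C)=\sum_{\text{pairs }\{\Sigma,\Sigma'\}\text{ of sheets at }x}\bigl[\ell(\Sigma)+\ell(\Sigma')\bigr].\tag{4}$$

**Step 4: inside $U$, the curve $C$ stays in $G$.** Apply (4) at a general point of $C\cap G$, lying on an edge $e$. There are four sheets, and they carry the labels of $e$. Hence
$$\kappa(C)=[(0,\gamma)]+[(1,\gamma)],\tag{5}$$
where $\gamma\in L(e)$ is the colour of the pairing. Since $\kappa(C)$ determines $\gamma$, this colour is the same at all general points of $C\cap G$. We call it the colour of $C$.

The element (5) is nonzero, and the sum of its coefficients is 0. At a general point of $C$ in $Z^\circ$ or $G'$, there would be one or three pairs of sheets. Then (4) would make the sum of the coefficients 1. At a general point of $C$ in $U\setminus Z$, there would be no sheets, and (4) would give $\kappa(C)=0$.

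All these cases are impossible. Therefore $(C\cap U)\setminus G$ is finite.

**Step 5: parity.** Let $C_\gamma$ be the union of the curves $C$ of colour $\gamma$, and let $x$ be any point of $G$. Each half-branch of $G$ at $x$ lies in exactly one $C_\gamma$, and we give it that colour. By Step 4, these are all the half-branches of $C_\gamma$ at $x$. By (F1), their number is even for each $\gamma$.

At an interior point of an edge, the two half-branches therefore have the same colour. This defines a locally constant colouring. It satisfies (a) by Step 4, and the parity at the vertices is (b).

**Step 6: analytic arcs.** Let $x\in C\cap G$ be general. Two sheets paired in Step 3 are joined by the image of an analytic arc in $N(\mathbb R)$ transverse to $D$.

Conversely, suppose an analytic arc $\theta(s)$, with $\theta(0)=x$, joins two distinct sheets. By analyticity it lies in one component $W_k$, and it avoids $E$ for small $s\ne0$. The coordinates of its lift to $N_k$ for $s\neq 0$ are meromorphic germs in $s$. They are integral over the ring $\mathbb R\{s\}$ of convergent power series, and hence analytic. So the lift extends to $s=0$, and both sheets belong to the same real point over $x$. They are therefore paired. This proves (c). ∎

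**End of the proof of Theorem D.** If $X(G)$ is homeomorphic to a real algebraic set, apply Proposition 4 with $U=X(G)$. The colour is constant on each open edge, so we obtain an even colouring. This proves 3 ⇒ 1.

Now suppose $X(G)$ is homeomorphic to a real analytic set. By (F4), we can cover it by open sets, each identified with the intersection of an algebraic set and an open ball. These identifications preserve analytic arcs in both directions.

Apply Proposition 4 on each of these open sets. By (c), two of the resulting colourings agree on their overlap outside a finite set. Being locally constant, they agree on the whole overlap. So they glue to an even colouring of $G$. This proves 4 ⇒ 1. ∎

## 7. Proofs of Theorems A, B and C

For types $T,T'$, let $G_{T,T'}$ be the graph with two vertices joined by two edges, of types $T$ and $T'$. Then $X(G_{T,T'})$ is the suspension of $F_T\sqcup F_{T'}$. Removing one vertex leaves the open cone on $F_T\sqcup F_{T'}$.

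**Lemma 5.** *The space $F_T\sqcup F_{T'}$ is an algebraic link if and only if $L(T)\cap L(T')\neq\emptyset$. In that case its open cone is homeomorphic to a real algebraic set.*

*Proof.* If the lists meet, then $G_{T,T'}$ has an even colouring. By Theorem D, the suspension is semialgebraically homeomorphic to a real algebraic set $Y$. Links are invariant under semialgebraic homeomorphisms (see [MP1, §1]), so $F_T\sqcup F_{T'}$ is an algebraic link. Moreover, the complement of a point $y_0$ in $Y$ is homeomorphic to the algebraic set
$$\{(y,s):y\in Y,\ s|y-y_0|^2=1\}.$$

Conversely, suppose $F_T\sqcup F_{T'}$ is an algebraic link. By local conic structure, its open cone is homeomorphic to an open semialgebraic subset of a real algebraic set. Proposition 4 then gives the two edges a common colour, which lies in both lists. ∎

**Proof of Theorem A.** Let $G$ be a triangle whose edges have types $*,a,b$. Their lists are
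$$\{a,b,c\},\qquad\{0,a\},\qquad\{0,b\}.$$
Any two of these lists meet. The open stars of the three vertices of $G$ cover $X(G)$, and by Lemma 5 each is homeomorphic to a real algebraic set.

An even colouring of a triangle gives all three edges the same colour. No colour lies in all three lists. By Theorem D, $X(G)$ is not homeomorphic to a real algebraic or real analytic set. ∎

**Proof of Theorem B.** We have
$$L(*)\cap L(a)=\{a\},\qquad L(a)\cap L(0)=\{0\},\qquad L(*)\cap L(0)=\emptyset .$$
Lemma 5 gives the first assertion. It also shows that $F_a\sqcup F_a$ is an algebraic link. So if $I$ is additive and vanishes on algebraic links, then
$$I(F_*\sqcup F_0)=I(F_*\sqcup F_a)+I(F_a\sqcup F_0)-I(F_a\sqcup F_a)=0 .$$
∎

**Proof of Theorem C.** Holyer [H] proved that it is NP-complete to decide whether a cubic graph has a proper edge colouring with three colours.

Given a cubic graph $Q$, construct a typed graph $G_Q$ as follows. Give every edge of $Q$ the type $*$. The number of vertices of $Q$ is even, so we can group them arbitrarily into pairs. For each pair and each $\gamma\in\{a,b,c\}$, join the two vertices by a new path of three edges, of types $*,\gamma,*$.

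Evenness at the two interior vertices of such a path means that its three edges have one colour. This colour lies in $L(*)\cap L(\gamma)=\{\gamma\}$. So each vertex of $Q$ meets one new edge of each colour $a,b,c$. Evenness at that vertex then means that its three edges in $Q$ have the three colours $a,b,c$. By Theorem D,
$$X(G_Q)\text{ is realizable}\iff Q\text{ is 3-edge-colourable}.$$

Fix triangulations of the five sets $F_T$ once and for all. Joining each $F_e$ to the two endpoints of $e$ triangulates $X(G_Q)$. This triangulation has size linear in the size of $Q$ and is computable in polynomial time. This proves NP-hardness for $n=4$.

Next let $\tilde G_Q$ be the bipartite double cover of $G_Q$, with the lifted types. Then $X(\tilde G_Q)\to X(G_Q)$ is a two-sheeted covering map. The preimage of $Q$ is a bipartite cubic graph, so it is 3-edge-colourable by König's theorem. Colour each lifted path of types $*,\gamma,*$ by $\gamma$. This gives an even colouring of $\tilde G_Q$, so $X(\tilde G_Q)$ is always realizable.

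The Petersen graph is not 3-edge-colourable. It therefore gives a non-realizable polyhedron with a realizable double cover.

For $n>4$, use $X(G_Q)\sqcup S^n$. It is realizable if $X(G_Q)$ is. Conversely, if it is realizable, then $X(G_Q)$ is identified with a union of connected components of a real algebraic set. Proposition 4 then gives an even colouring of $G_Q$. The double cover $X(\tilde G_Q)\sqcup S^n\sqcup S^n$ is always realizable. ∎

Theorem C is a lower bound only. We do not know whether realizability in a fixed dimension $n\ge4$ is in NP, or even whether it is decidable.
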